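\documentclass{elsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Hom}{\textup{Hom}}
\newcommand{\RHom}{\textup{RHom}}
\newcommand{\End}{\textup{End}}
\newcommand{\Ext}{\textup{Ext}}
\newcommand{\add}{\textup{add}\,}
\newcommand{\thick}{\textup{thick}}
\newcommand{\tors}{\textup{tors}}
\newcommand{\Tam}{\textup{Tam}}
\newcommand{\Dyck}{\textup{Dyck}}
\newcommand{\op}{^{\textup{op}}}
\newcommand{\Db}{\mathcal{D}^b}
\newcommand{\zL}{\Lambda}
\newcommand{\zG}{\Gamma}
\newcommand{\zS}{\Sigma}
\newcommand{\zl}{\lambda}
\newcommand{\zo}{\omega}

\begin{document}

\begin{frontmatter}
\title{Tamari lattices, Dyck lattices and replicated algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chapoton conjectured that the Tamari lattice and the lattice of Dyck paths
have derived equivalent incidence algebras. We prove this over any field, and
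more generally for the Tamari and Dyck lattices attached to an arbitrary
lattice path. We also prove that every Cambrian lattice of type $A$, $B$ or $C$
is derived equivalent to the lattice of order ideals of the root poset.

\noindent Finally, we show that a replicated algebra of each rational Tamari
lattice is derived equivalent to a higher Auslander algebra of type $A$. Hence
these lattices, and in particular the $m$-Tamari lattices, are fractionally
Calabi-Yau.
\end{abstract}
\end{frontmatter}

\setcounter{section}{-1}

\begin{section}{Introduction}
The Catalan numbers count the elements of two classical lattices. The Tamari
lattice consists of binary trees ordered by rotation or, equivalently, of the
torsion classes of a linearly oriented quiver of type $A_n$. The Dyck lattice
consists of Dyck paths ordered by inclusion or, equivalently, of the order
ideals of the root poset of type $A_n$. They are not isomorphic for $n\ge 2$,
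since only the second is distributive. Nevertheless, Chapoton conjectured that
their incidence algebras are derived equivalent (see \cite{C1,CLR}). He expects
the same for the Cambrian lattices \cite{Re} and the root poset of any finite
root system, and he expects all these lattices to be fractionally Calabi-Yau
(see \cite{C2,Y}).

Each of the two families has been studied on its own. Ladkani proved that the
derived category of a simply-laced Cambrian lattice does not depend on the
orientation \cite{L1}. The fractional Calabi-Yau property was established by
Rognerud for the Tamari lattices \cite{Ro} and by Kleinau for the Cambrian
lattices \cite{K}. On the distributive side, Y{\i}ld{\i}r{\i}m \cite{Y} and
Gottesman \cite{G} treated the lattice of order ideals of a rectangle, and Xing
\cite{X} studied algebras attached to rational Dyck paths. To our knowledge, the
conjectured equivalence between the two families has remained open. The purpose
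of this paper is to prove it.

Our construction bears some resemblance to one of Assem, Br\"ustle, Schiffler and Todorov
\cite{ABST1,ABST2}. They work with the $m$-replicated algebra $A^{(m)}$, a
triangular matrix algebra whose $m+1$ diagonal blocks are translates of $A$
under the Nakayama functor. Its module category contains a fundamental domain
for the $m$-cluster category, and the cluster tilting objects become actual
tilting modules. We consider triangular matrix algebras whose
blocks vary. Both of our lattices are built by repeatedly gluing smaller posets
along a chain, and the two gluings differ by the Nakayama functors of the blocks.
This twist, which takes place in derived categories, is realized by a tilting
module over the glued algebra.

The argument applies to the lattices $\Tam(\zo)$ and $\Dyck(\zo)$ of all paths
lying above a given lattice path $\zo$. The former is known as a $\nu$-Tamari
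lattice \cite{PV}, but we keep the letter $\nu$ for the Nakayama functor.

\begin{thm}\label{thmA}
For every lattice path $\zo$, the incidence algebras of $\Tam(\zo)$ and
$\Dyck(\zo)$ over any field are derived equivalent. In particular, the Tamari
lattice is derived equivalent to the Dyck lattice.
\end{thm}

Our construction allows coefficients. A suitable choice of them, together with a
change of fundamental domain in the derived category of a quiver, gives the next
theorem.

\begin{thm}\label{thmB}
Let $\Phi$ be a root system of type $A_n$, $B_n$, $C_n$ or $G_2$. Every Cambrian
lattice of $\Phi$ is derived equivalent to the lattice of order ideals of the
root poset $\Phi^+$.
\end{thm}

We do not settle the corresponding question in types $D$, $E$ and $F_4$.

Now let $a,b$ be coprime positive integers. The {\em rational Tamari lattice}
$\Tam(a,b)$ is $\Tam(\zo)$, where $\zo$ is the lowest path from $(0,0)$ to
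$(b,a)$ which stays weakly above the diagonal. For $(a,b)=(n,mn+1)$, it is the
$m$-Tamari lattice. Here the replicated algebra itself appears.

\begin{thm}\label{thmC}
Let $a,b$ be coprime and $\zL$ be the incidence algebra of $\Tam(a,b)$. Then
$\zL^{(a+b-1)}$ is derived equivalent to the higher Auslander algebra $A(a,b)$
of type $A$, and
\[ \nu_\zL^{\,a+b+1}\cong[(a-1)(b-1)] \]
as functors on the bounded derived category of $\zL$.
\end{thm}

The case $(a,b)=(n,n+1)$ of the last formula is Rognerud's theorem. Besides
Theorem \ref{thmA}, the proof uses a tilting complex over $A(a,b)$ indexed by
rational Dyck paths. This complex is due to Xing \cite{X}, and the resulting
statement on Dyck lattices goes back to a conjecture in \cite{CLR}. We include
short proofs of these steps, but we claim as new only the conclusion for Tamari
lattices.

The paper is arranged as follows. Section 1 contains our conventions and the
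definitions of the lattices. In section 2, we construct the tilting module on
which everything rests. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are then
proved in sections 3, 4 and 5, respectively, and we close with an example.
\end{section}

\begin{section}{Preliminaries}
\begin{subsection}{Notation}
We fix a field $k$ and write $D=\Hom_k(-,k)$. All algebras are finite
dimensional and have finite global dimension, and modules are finite dimensional
right modules. The bounded derived category of $\zL$ is denoted by $\Db(\zL)$.
Its Serre functor is the Nakayama functor $\nu=\nu_\zL=-\otimes^L_\zL D\zL$,
which sends the indecomposable projective $P_x$ to the indecomposable injective
$I_x$. The algebra is {\em fractionally Calabi-Yau} if a positive power of $\nu$
is isomorphic to a shift.

We write $\thick(\mathcal{X})$ for the thick subcategory generated by
$\mathcal{X}$, and $\Hom^*(X,Y)=\oplus_t\Hom(X,Y[t])$. An object $T$ is a
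{\em tilting complex} if $\Hom^*(T,T)$ is concentrated in degree zero and
$\thick(T)=\Db(\zL)$. A module with this property is a {\em tilting module}.
For such a $T$, there is a $k$-linear triangle equivalence
$\Db(\zL)\to\Db(\End\,T)$ sending the summands of $T$ to the corresponding
projectives \cite{Ri1}. Derived equivalence is preserved by passing to opposite
algebras and by tensoring with a fixed algebra \cite{Ri2}. We denote external
tensor products by $\boxtimes$, and use the K\"unneth formula and the isomorphism
$\nu(X\boxtimes Y)\cong\nu X\boxtimes\nu Y$ without comment.

The {\em $m$-replicated algebra} $\zL^{(m)}$ is the lower triangular matrix
algebra with $m+1$ copies of $\zL$ on the diagonal, copies of $D\zL$ immediately
below it, and zeros elsewhere (see \cite{ABST2}).
\end{subsection}

\begin{subsection}{Posets}
Posets are finite, and products of posets carry the componentwise order. We set
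$C_m=\{0<1<\cdots<m\}$. Modules over the incidence algebra $kX$ are contravariant
functors on $X$. Thus $P_x$ is the thin module supported on $\{y\le x\}$, and
$\Hom(P_x,P_y)=k$ exactly when $x\le y$. Two posets are {\em derived equivalent}
if their incidence algebras are.

For monotone maps $f:X\to Y$ and $g:Y\to X$, we write $f\dashv g$ if $f(x)\le y$
is equivalent to $x\le g(y)$. This amounts to $1\le gf$ and $fg\le 1$.

Given posets $X_0,\ldots,X_m$ and monotone maps $f_i:X_i\to X_{i+1}$, let
$f_{ij}:X_i\to X_j$ be the composites. We denote by $\zS(X,f)$ the poset of pairs
$(i,x)$ with $x\in X_i$, where
\[ (i,x)\le(j,y)\quad\textup{if and only if}\quad i\le j
\ \textup{ and }\ f_{ij}(x)\le y. \]
\end{subsection}

\begin{subsection}{The Tamari and Dyck lattices}\label{section 1.3}
Let $\zo=E^{c_0}NE^{c_1}\cdots NE^{c_n}$ be a path with east steps $E$ and north
steps $N$, and put $s_j=c_0+\cdots+c_j$. Consider a path with the same endpoints
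lying weakly above $\zo$. Let $a_j$ be the horizontal distance between its
$j$-th north step and that of $\zo$, and set $a_0=0$. The path is determined by
$(a_1,\ldots,a_n)$, and the sequences which occur are those satisfying
\begin{equation}\label{area}
0\le a_j\le a_{j-1}+c_{j-1}\qquad(1\le j\le n).
\end{equation}
The lattice $\Dyck(\zo)$ is this set with the componentwise order.

The lattice $\Tam(\zo)$ of \cite{PV} has the same elements. In these
coordinates, its order is generated by the following {\em rotations}. Choose $j$
with $a_j<a_{j-1}+c_{j-1}$, let $l\ge j$ be maximal such that $a_t>a_j$ for all
$j<t\le l$, and add $1$ to each of $a_j,\ldots,a_l$. The classical lattices are
obtained when all the $c_j$ equal $1$.
\end{subsection}

\begin{subsection}{Cambrian lattices and root posets}\label{section 1.4}
The Cambrian lattices of type $A_n$ are the lattices $\tors\,Q$ of torsion
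classes of $kQ$-modules, where $Q$ is a quiver of type $A_n$ \cite{IT}. Those of
types $B_n$ and $C_n$ are the sublattices $\tors^\sigma Q$ of $\sigma$-invariant
torsion classes, where $Q$ is a quiver of type $A_{2n-1}$ invariant under the
flip $\sigma$ of the diagram \cite{Re,IT}. We treat both cases together by
allowing $\sigma=1$. Duality gives
$(\tors^\sigma Q)\op\cong\tors^\sigma(Q\op)$.

The root poset of type $A_n$ is the set of intervals of $\{1,\ldots,n\}$, ordered
by inclusion. The root posets of types $B_n$ and $C_n$ are both isomorphic to the
poset of $\sigma$-orbits in the root poset of type $A_{2n-1}$. Their order ideals
are therefore the $\sigma$-invariant order ideals of the latter.
\end{subsection}
\end{section}

\begin{section}{Tilting modules over triangular matrix algebras}

\begin{subsection}{Layered algebras}
Our constructions will be iterated, so we need equivalences which remember the
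block structure.

\begin{defn}
A {\em layered algebra} is a quotient $\zL$ of the path algebra of an acyclic
quiver by an admissible ideal, together with an integer $h(x)$ for each vertex
$x$, such that $\Hom(P_x,P_y)\ne0$ implies $h(x)\le h(y)$. We call $h(x)$ the
{\em level} of $x$.
\end{defn}

For a layered algebra, we set
\[ \mathcal{P}_i=\thick(P_x\mid h(x)\le i),\qquad
   \mathcal{I}_i=\thick(I_x\mid h(x)>i). \]
Since the quiver is acyclic, $\mathcal{P}_i$ consists of the complexes whose
cohomology has only composition factors of level at most $i$. Hence
$\mathcal{P}_i$ is the left orthogonal of $\mathcal{I}_i$. We write
$\zL\approx\zL'$ if there is a $k$-linear triangle equivalence
$\Db(\zL)\to\Db(\zL')$ mapping $\mathcal{P}_i$ onto $\mathcal{P}_i$ for each $i$.
For this, it suffices that it maps $\mathcal{I}_i$ onto $\mathcal{I}_i$ for
each $i$.

Let $C$ be a finite interval of integers and $g:C\to\mathbb{Z}$ be
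non-decreasing. Let $e\in kC\otimes\zL$ be the sum of the idempotents at the
vertices $(i,x)$ with $h(x)\le g(i)$. We define
\[ \zL\langle g\rangle=e(kC\otimes\zL)e,\qquad
   \zL\{g\}=(kC\otimes\zL)/(1-e), \]
where $(1-e)$ is the ideal generated by $1-e$. Both are layered algebras, the
level of $(i,x)$ being $i$. If $\zL=kX$, then $\zL\langle g\rangle$ is the
incidence algebra of the subposet $\{(i,x)\mid h(x)\le g(i)\}$ of $C\times X$.

\begin{lem}\label{lem corner}
If $\zL\approx\zL'$, then $\zL\langle g\rangle\approx\zL'\langle g\rangle$.
\end{lem}
\begin{pf}
Let $T_y\in\Db(\zL)$ correspond to the projective $\zL'$-module $P_y$. For every
$j$, the $T_y$ with $h(y)\le j$ generate $\mathcal{P}_j$. For $h(y)\le g(i)$, put
$U_{(i,y)}=P_i\boxtimes T_y$ in $\Db(kC\otimes\zL)$. Then
\[ \Hom^*(U_{(i,y)},U_{(j,z)})=\Hom_{kC}(P_i,P_j)\otimes\Hom_{\zL'}(P_y,P_z), \]
compatibly with composition. So the sum $U$ of these objects has no non-zero
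morphisms to its non-trivial shifts, and $\End\,U=\zL'\langle g\rangle$.

For fixed $i$, the $U_{(i,y)}$ generate the same thick subcategory as the
projectives $P_i\boxtimes P_x$ with $h(x)\le g(i)$. All of these projectives
together generate a subcategory equivalent to $\Db(\zL\langle g\rangle)$. Hence
$U$ is a tilting complex over $\zL\langle g\rangle$, and the associated
equivalence respects the subcategories $\mathcal{P}_i$.\qed
\end{pf}
\end{subsection}

\begin{subsection}{The tilting module}
Let $R$ be a layered algebra, and $\varepsilon_i$ be the sum of the idempotents
of level $i$. Then $R$ is a lower triangular matrix algebra with diagonal blocks
$A_i=\varepsilon_iR\varepsilon_i$. The restriction $M\mapsto M\varepsilon_i$ has
the right adjoint
\[ G_i=\Hom_{A_i}(R\varepsilon_i,-), \]
and $G_i(M)\varepsilon_j=0$ for $j<i$. For a vertex $x$ of level $i$, we put
$T_x=G_i(e_xA_i)$.

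\begin{thm}\label{thm tilt}
Assume that each $G_i$ is exact, and that $T_x\varepsilon_j$ is a projective
$A_j$-module for all $x$ and $j$. Then $T=\oplus_xT_x$ is a tilting module.
Moreover, $\End\,T$ is a layered algebra with the same vertices and levels as
$R$, and $R\approx\End\,T$.
\end{thm}
\begin{pf}
Let $h(y)=j$. Since $G_j$ and its left adjoint are exact, we have
\begin{equation}\label{adj}
\Ext^t_R(T_x,T_y)\cong\Ext^t_{A_j}(T_x\varepsilon_j,\,e_yA_j).
\end{equation}
This vanishes for $t>0$, because $T_x\varepsilon_j$ is projective. For $t=0$, it
vanishes if $h(x)>j$, and it equals $e_yA_je_x$ if $h(x)=j$. Thus $\End\,T$ is
layered.

The functor $G_j$ sends the injective $A_j$-module at $y$ to $I_y$. As $A_j$ has
finite global dimension and $G_j$ is exact, it follows that
\[ \thick(T_y\mid h(y)=j)=\thick(I_y\mid h(y)=j). \]
So $T$ is a tilting module, and $\mathcal{I}_i=\thick(T_y\mid h(y)>i)$. Compose
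the equivalence defined by $T$ with the Nakayama functor of $\End\,T$. The result
sends $T_y$ to the injective at $y$, hence it maps $\mathcal{I}_i$ onto
$\mathcal{I}_i$.\qed
\end{pf}
\end{subsection}

\begin{subsection}{Two applications}
We regard $k\zS(X,f)$ as a layered algebra in which $(i,x)$ has level $i$.

\begin{cor}\label{cor adj}
Let $X_0,\ldots,X_m$ be posets. Let $l_i,r_i:X_i\to X_{i+1}$ and
$p_i:X_{i+1}\to X_i$ be monotone maps with $l_i\dashv p_i\dashv r_i$. Then
$k\zS(X,l)\approx k\zS(X,r)$.
\end{cor}
\begin{pf}
The composites satisfy $l_{ij}\dashv p_{ij}\dashv r_{ij}$. Take $R=k\zS(X,l)$.
For $i\le j$, the restriction of $P_{(j,y)}$ to $X_i$ is supported on
$\{x\mid l_{ij}(x)\le y\}$, so it is the projective module $P_{p_{ij}(y)}$.
Therefore
\[ G_i(M)(j,y)=\Hom_{kX_i}(P_{p_{ij}(y)},M)=M(p_{ij}(y)), \]
and $G_i$ is exact. It also follows that $T_{(i,x)}$ is the thin module supported
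on
\[ \{(j,y)\mid j\ge i,\ p_{ij}(y)\le x\}=\{(j,y)\mid j\ge i,\ y\le r_{ij}(x)\}. \]
Its restriction to $X_j$ is $P_{r_{ij}(x)}$ for $j\ge i$, so Theorem
\ref{thm tilt} applies.

By (\ref{adj}), the space $\Hom(T_{(i,x)},T_{(j,y)})$ is one-dimensional if
$i\le j$ and $r_{ij}(x)\le y$, and is zero otherwise. In the first case, the
quotient of $T_{(i,x)}$ supported in the levels at least $j$ is a submodule of
$T_{(j,y)}$. This gives a non-zero morphism which is the identity on the
intersection of the supports. These morphisms are closed under composition,
whence $\End\,T\cong k\zS(X,r)$.\qed
\end{pf}

\begin{rem}
Composition with $p_i$ defines an exact functor which sends $I_x$ to
$I_{l_i(x)}$ and $P_x$ to $P_{r_i(x)}$. So the derived induction functors along
$l_i$ and $r_i$ are conjugate under the Nakayama functors of the blocks. This is
the twist mentioned in the introduction.
\end{rem}

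\begin{cor}\label{cor quot}
For every layered algebra $\zL$ and every $g$, we have
$\zL\{g\}\approx\zL\langle g\rangle$.
\end{cor}
\begin{pf}
Take $R=\zL\{g\}$. An $R$-module is a sequence of $\zL$-modules and morphisms
$\cdots\to M_{i+1}\to M_i\to\cdots$, indexed by $C$, in which the composition
factors of $M_i$ have level at most $g(i)$. The $A_i$-modules are the
$\zL$-modules with this property, and the indecomposable projective ones are the
$P_x$ with $h(x)\le g(i)$.

Since $g$ is non-decreasing, $G_i(M)=I_i\boxtimes M$, the sequence equal to $M$
in the positions $j\ge i$ and to zero elsewhere. So Theorem \ref{thm tilt}
applies, with $T_{(i,x)}=I_i\boxtimes P_x$. We have
$\End(\oplus_iI_i)\cong kC$, and hence $\End\,T\cong\zL\langle g\rangle$.\qed
\end{pf}
\end{subsection}
\end{section}

\begin{section}{The Tamari lattice and the Dyck lattice}

\begin{subsection}{Chain functors}
Let $\mathbf{C}$ be the category of non-empty finite chains and of the monotone
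maps which preserve least elements.

\begin{defn}
A {\em chain functor} is a functor $F$ from $\mathbf{C}$ to posets such that
\begin{enumerate}
\item $\varphi\le\psi$ implies $F(\varphi)\le F(\psi)$, and
\item the image of the map $F(C_m)\to F(C_{m+1})$ induced by the inclusion is an
order ideal, for each $m$.
\end{enumerate}
\end{defn}

By (1), a chain functor preserves the relation $\dashv$. If $V$ is a subchain of
$C$ containing its least element, then the inclusion has a retraction in
$\mathbf{C}$. We may therefore identify $F(V)$ with a subposet of $F(C)$. The
{\em level} $h(x)$ of $x\in F(C_m)$ is the least $i$ such that $x\in F(C_i)$.
By (2), this makes $kF(C_m)$ a layered algebra.

For $c\ge0$, let $C*c$ be the chain obtained by adding $c$ new elements on top
of $C$. We extend morphisms by the identity on the new elements. Define
\[ (\Theta_cF)(C)=\{(v,x)\in C\times F(C*c)\mid x\in F(C_{\le v}*c)\}, \]
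and let $\varphi:C\to C'$ act by
$(v,x)\mapsto(\varphi(v),F(\varphi*c)(x))$. This is well defined, because
$\varphi*c$ maps $C_{\le v}*c$ into $C'_{\le\varphi(v)}*c$. Condition (1) is
inherited from $F$. Inside $(\Theta_cF)(C_{m+1})$, the subposet
$(\Theta_cF)(C_m)$ is given by $v\le m$. Hence $\Theta_cF$ is a chain functor,
and the level of $(v,x)$ is $v$.

\begin{prop}\label{prop step}
Let $F$ be a chain functor and $g:C_m\to\mathbb{Z}$ be given by $g(i)=i+c$. Then
\[ k(\Theta_cF)(C_m)\approx\big(kF(C_{m+c})\big)\langle g\rangle. \]
\end{prop}
\begin{pf}
For $1\le j\le d+1$, let $\delta^j:C_d\to C_{d+1}$ be the injection which omits
$j$. For $1\le j\le d$, let $\pi^j:C_{d+1}\to C_d$ be the surjection which takes
the value $j$ twice. These are morphisms of $\mathbf{C}$. The maps $\delta^{j+1}$
and $\delta^j$ select, respectively, the least and the greatest element of each
fibre of $\pi^j$. Therefore
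\[ \delta^{j+1}\dashv\pi^j\dashv\delta^j. \]
Put $X_i=F(C_{i+c})$ for $0\le i\le m$. For $1\le t\le c+1$, let $\zS_t$ be the
poset $\zS(X,f)$ with $f_i=F(\delta^{i+t})$. Since $F$ preserves $\dashv$,
Corollary \ref{cor adj} gives $k\zS_{t+1}\approx k\zS_t$ for $1\le t\le c$.

Under the identification $C_i*c=C_{i+c}$, the inclusion of $C_i*c$ in $C_{i+1}*c$
is $\delta^{i+1}$. Hence $\zS_1=(\Theta_cF)(C_m)$. On the other hand,
$\delta^{i+c+1}$ is the ordinary inclusion of $C_{i+c}$ in $C_{i+c+1}$. Hence
$\zS_{c+1}$ is the subposet of $C_m\times F(C_{m+c})$ defined by
$h(x)\le i+c$.\qed
\end{pf}
\end{subsection}

\begin{subsection}{Bracket vectors}
We keep the notation of section \ref{section 1.3}. A {\em bracket vector} is a
sequence $b=(b_1,\ldots,b_n)$ such that $b_j\in V_{j-1}$ for each $j$, where
\[ V_0=C_{c_0},\qquad
V_j=\{v\in V_{j-1}\mid v\le b_j\}\cup\{s_{j-1}+1,\ldots,s_j\}. \]
Thus $V_j=V_j(b)$ consists of the $v\in C_{s_j}$ such that, for each $i\le j$,
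either $v\le b_i$ or $v>s_{i-1}$. The next lemma is a variant of the description
of $\Tam(\zo)$ in \cite{CPS}.

\begin{lem}\label{lem bracket}
The set of bracket vectors, ordered componentwise, is isomorphic to $\Tam(\zo)$.
\end{lem}
\begin{pf}
Let $a_j$ be the number of elements of $V_{j-1}$ smaller than $b_j$. Then $V_j$
has $a_j+c_j+1$ elements, so $b\mapsto a$ is a bijection onto the set
(\ref{area}).

We have $a_j<a_{j-1}+c_{j-1}$ exactly when $b_j$ has a successor $\beta$ in
$V_{j-1}$. Assume this, and let $l\ge j$ be maximal such that $b_t>b_j$ for all
$j<t\le l$. These $b_t$ exceed $s_{j-1}$, hence they exceed $\beta$. So replacing
$b_j$ by $\beta$ adds $\beta$ to $V_j,\ldots,V_l$ and leaves the other $V_t$
unchanged. The result is a bracket vector, and the effect on $a$ is to add $1$ to
$a_j,\ldots,a_l$.

For $j<t\le l+1$, the element $b_j$ lies in $V_{t-1}$ and has $a_j$ elements
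below it. So, in this range, $b_t>b_j$ is equivalent to $a_t>a_j$. Thus our move
is the rotation at $j$.

Finally, let $b<b'$ and let $j$ be the first index at which they differ. Then
$b'_j\in V_{j-1}(b)$, so the move at $j$ is defined, and its result is still at
most $b'$. Hence these moves generate the componentwise order.\qed
\end{pf}
\end{subsection}

\begin{subsection}{Main result}
For a chain functor $F$, we define two posets, both ordered componentwise:
\begin{enumerate}
\item $\Tam(\zo,F)$ consists of the pairs $(b,x)$, where $b$ is a bracket vector
and $x\in F(V_n(b))\subset F(C_{s_n})$;
\item $\Dyck(\zo,F)$ consists of the pairs $(a,x)$, where $a$ satisfies
(\ref{area}) and $x\in F(C_{s_n})$ has level at most $a_n+c_n$.
\end{enumerate}

\begin{thm}\label{thm main}
The posets $\Tam(\zo,F)$ and $\Dyck(\zo,F)$ are derived equivalent.
\end{thm}
\begin{pf}
Put $F_j=\Theta_{c_{j+1}}\cdots\Theta_{c_n}F$, so that $F_n=F$. An element of
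$F_{j-1}(V_{j-1})$ is a pair consisting of some $b_j\in V_{j-1}$ and an element
of $F_j(V_j)$, and the order is componentwise. Therefore
$F_0(C_{c_0})=\Tam(\zo,F)$.

Let $g_j:C_{s_{j-1}}\to\mathbb{Z}$ be given by $g_j(i)=i+c_j$. By Proposition
\ref{prop step},
\[ kF_{j-1}(C_{s_{j-1}})\approx\big(kF_j(C_{s_j})\big)\langle g_j\rangle
\qquad(1\le j\le n). \]
Repeated use of Lemma \ref{lem corner} now yields
\[ kF_0(C_{c_0})\approx
\big(kF(C_{s_n})\big)\langle g_n\rangle\cdots\langle g_1\rangle. \]
The right-hand side is the incidence algebra of the poset of sequences
$(a_1,\ldots,a_n,x)$ with $0\le a_1\le c_0$, $0\le a_{j+1}\le a_j+c_j$ and
$h(x)\le a_n+c_n$. This poset is $\Dyck(\zo,F)$.\qed
\end{pf}

Taking for $F$ the constant functor whose value is a point, and applying Lemma
\ref{lem bracket}, we obtain Theorem \ref{thmA}.
\end{subsection}
\end{section}

\begin{section}{Cambrian lattices and root posets}

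\begin{subsection}{Changing the fundamental domain}
We first show that the orientation is irrelevant. For $\sigma=1$, this is due to
Ladkani \cite{L1}. We follow his method, and the next lemma is his.

\begin{lem}\label{lem flip}
Let $g:Y\to X$ be monotone. Let $Z^-$ and $Z^+$ be the posets obtained from the
disjoint union of $X$ and $Y$ by adding, respectively, the relations $y<x$ for
$g(y)\le x$ and the relations $x<y$ for $x\le g(y)$. Then $Z^-$ and $Z^+$ are
derived equivalent.
\end{lem}
\begin{pf}
Over $kZ^-$, put $T_x=P_x$ and $T_y=P_{g(y)}/P_y$. These modules generate the
derived category. The complex $\RHom(T_y,M)$ is $M(g(y))\to M(y)$, in degrees
$0$ and $1$, and it is acyclic for $M=P_x$. It follows that
\[ \Hom^*(T_y,T_x)=0,\qquad \Hom^*(T_y,T_{y'})=P_{y'}(y),\qquad
\Hom^*(T_x,T_z)=T_z(x), \]
all in degree zero. So $\Hom^*(T_z,T_{z'})$ is $k$ if $z\le z'$ in $Z^+$, and is
zero otherwise. The non-zero spaces are spanned by the morphisms induced by the
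inclusions between the $P_x$, and these are closed under composition. Hence
$\oplus_zT_z$ is a tilting module with endomorphism algebra $kZ^+$.\qed
\end{pf}

\begin{prop}\label{prop orient}
Up to derived equivalence, $\tors^\sigma Q$ does not depend on the choice of the
$\sigma$-invariant orientation $Q$.
\end{prop}
\begin{pf}
Any two invariant orientations are connected by reflections at $\sigma$-orbits of
sinks. So let $W$ be such an orbit, and $Q'$ be the reflected quiver. Let $S$ and
$S'$ be the sums of the simple modules at $W$ over $Q$ and $Q'$, respectively.

The reflection functor identifies the two derived categories. It replaces the
fundamental domain $\textup{mod}\,kQ$ for the shift by $\textup{mod}\,kQ'$, which
is obtained by removing the summands of $S$ and adding those of $S'=S[1]$. It
does not change the restriction to $Q\setminus W$ of the remaining
indecomposables. By \cite{HRS}, torsion classes correspond to the aisles lying
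between $\mathcal{D}_Q^{\le-1}$ and $\mathcal{D}_Q^{\le0}$. Consider the
invariant aisles between $\mathcal{D}_Q^{\le-1}$ and $\mathcal{D}_{Q'}^{\le0}$.
They form a poset $X$ which is identified both with the invariant torsion classes
of $Q$ not containing $S$ and with those of $Q'$ containing $S'$.

Let $Y=\tors^\sigma(Q\setminus W)$. The invariant torsion classes of $Q$
containing $S$ are the classes
\[ \hat y=\{M\mid M|_{Q\setminus W}\in y\}\qquad(y\in Y). \]
Let $g(y)=\{M\in\hat y\mid\Hom(M,S)=0\}$. This is the greatest element of $X$
contained in $\hat y$. Hence $\tors^\sigma Q=Z^+$.

Since $W$ consists of sources of $Q'$, the invariant torsion classes of $Q'$ not
containing $S'$ are the elements of $Y$. Viewed in $Q'$, the class $g(y)$
consists of all modules whose restriction to $Q\setminus W$ lies in $y$. Such a
module is an extension of a module in $\add S'$ by a module in $y$. So $g(y)$ is
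the least element of $X$ containing $y$. Hence $\tors^\sigma Q'=Z^-$, and Lemma
\ref{lem flip} applies.\qed
\end{pf}
\end{subsection}

\begin{subsection}{Types $A$, $B$ and $C$}
We identify the indecomposable modules over a quiver of type $A$ with their
supports, which are intervals.

\begin{lem}\label{lem tors}
A set $\mathcal{X}$ of intervals is the set of indecomposables of a torsion class
if and only if it is closed under indecomposable quotients and under unions of
two disjoint adjacent intervals.
\end{lem}
\begin{pf}
The union of two disjoint adjacent intervals is an extension of one by the other,
so the conditions are necessary. Conversely, let $M$ be an indecomposable in the
torsion class generated by $\mathcal{X}$. There is a non-zero morphism from an
element of $\mathcal{X}$ to $M$. Its image is an interval, hence lies in
$\mathcal{X}$. Its cokernel is a sum of at most two intervals adjacent to the
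image, and they lie in $\mathcal{X}$ by induction on the length. Thus
$M\in\mathcal{X}$.\qed
\end{pf}

Let $\zo_n$ be the path with $c_0=\cdots=c_n=1$, so that $s_j=j+1$. We write
$(i,j]=\{i+1,\ldots,j\}$.

\begin{lem}\label{lem A}
Let $Q$ be the quiver $1\leftarrow2\leftarrow\cdots\leftarrow n$. Then
$(\tors\,Q)\op\cong\Tam(\zo_n)$. The lattice of order ideals of the root poset of
type $A_n$ is $\Dyck(\zo_n)$.
\end{lem}
\begin{pf}
The non-zero quotients of $(i,j]$ are the $(p,j]$ with $i\le p<j$. So a set
closed under quotients has the form $\{(i,j]\mid b_j\le i<j\}$ with
$0\le b_j\le j$. It is closed under unions exactly when $b_j\le p<j$ implies
$b_j\le b_p$, that is, when $b$ is a bracket vector. Inclusion reverses the
componentwise order.

For an order ideal, let $a_j$ be the number of its intervals with greatest
element $j$. Closure under subintervals is then expressed by (\ref{area}).\qed
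\end{pf}

For a chain $C$, let $C^+$ be $C$ without its least element. Let $B(C)$ be the
poset of the order ideals of $C^+\times C^+$ which are invariant under exchanging
the factors. For $\varphi:C\to C'$ in $\mathbf{C}$, put
\[ B(\varphi)(\zl)=\{(u,v)\in C'^+\times C'^+\mid
(u,v)\le(\varphi(p),\varphi(q))\textup{ for some }(p,q)\in\zl\}. \]
This is functorial because morphisms preserve least elements, and $B$ is clearly
a chain functor. For a subchain $V\subset C$ containing the least element, $B(V)$
consists of the $\zl\in B(C)$ whose maximal elements lie in $V\times V$.

\begin{lem}\label{lem B}
Let $Q$ be the quiver
$1\leftarrow\cdots\leftarrow n\rightarrow\cdots\rightarrow2n-1$. Then
$(\tors^\sigma Q)\op\cong\Tam(\zo_{n-1},B)$. The lattice of order ideals of the
root poset of type $B_n$ is $\Dyck(\zo_{n-1},B)$.
\end{lem}
\begin{pf}
The intervals containing $n$ are the $M_{uv}=\{u,\ldots,2n-v\}$ with
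$1\le u,v\le n$. The non-zero quotients of $M_{uv}$ are the $M_{u'v'}$ with
$(u',v')\ge(u,v)$. An invariant torsion class is therefore determined by two
data: the bracket vector $b$ of its restriction to $\{1,\ldots,n-1\}$, and the
set $\zl\in B(C_n)$ of the pairs $(u,v)$ such that $M_{uv}$ does not belong to
it. By Lemma \ref{lem tors} and symmetry, the only further condition is that the
class contains $(b_p,p]\cup M_{p+1,v}$ whenever it contains $M_{p+1,v}$. In other
words,
\begin{equation}\label{condB}
(b_p+1,v)\in\zl\quad\textup{implies}\quad(p+1,v)\in\zl\qquad(1\le p\le n-1).
\end{equation}
Now $V_{n-1}(b)$ is the set of $u\in C_n$ which lie in none of the intervals
$(b_p,p]$. If (\ref{condB}) holds, then no maximal element of $\zl$ has a
coordinate in $(b_p,p]$. Conversely, assume that the maximal elements have their
coordinates in $V_{n-1}(b)$. A maximal element above $(b_p+1,v)$ then has first
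coordinate greater than $p$, which gives (\ref{condB}). So (\ref{condB}) says
that $\zl\in B(V_{n-1}(b))$. Inclusion of torsion classes reverses the order on
both $b$ and $\zl$, and the first statement follows.

An invariant order ideal of intervals is determined by its part inside
$\{1,\ldots,n-1\}$, which is an element $a$ of $\Dyck(\zo_{n-1})$, and by the set
$\zl\in B(C_n)$ of the pairs $(u,v)$ such that it contains
$\{n-u+1,\ldots,n+v-1\}$. The only further condition is that $u-1\le a_{n-1}$ for
all $(u,v)\in\zl$. This says that $\zl$ has level at most $a_{n-1}+1$.\qed
\end{pf}

We can now prove Theorem \ref{thmB}.

\begin{thm}\label{thm camb}
In types $A_n$, $B_n$, $C_n$ and $G_2$, every Cambrian lattice is derived
equivalent to the lattice of order ideals of the root poset.
\end{thm}
\begin{pf}
In the first three types, Lemmas \ref{lem A} and \ref{lem B} and Theorem
\ref{thm main} prove the statement for
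$(\tors^\sigma Q)\op\cong\tors^\sigma(Q\op)$, where $Q$ is one particular quiver.
Proposition \ref{prop orient} extends it to all orientations.

In type $G_2$, the Cambrian lattice consists of a least and a greatest element
with two incomparable chains between them, having one and five elements. It is
$\zS(X,r)$ for $X_0=C_1$, $X_1=C_5$, $r(0)=0$ and $r(1)=5$. The root poset
consists of two minimal elements below a chain of four, so its lattice of order
ideals is $\zS(X,l)$, where $l$ is the inclusion. For $p(v)=\min(v,1)$ we have
$l\dashv p\dashv r$, and we apply Corollary \ref{cor adj}.\qed
\end{pf}

Kleinau's theorem \cite{K} states that every Cambrian lattice is fractionally
Calabi-Yau. It has the following consequence.

\begin{cor}
The lattice of order ideals of the root poset of type $A_n$, $B_n$, $C_n$ or
$G_2$ is fractionally Calabi-Yau.
\end{cor}
\end{subsection}
\end{section}

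\begin{section}{Rational Tamari lattices and replicated algebras}

\begin{subsection}{Preparatory results}
A replicated algebra arises whenever the derived category is generated by
sufficiently independent Nakayama translates of one object.

\begin{lem}\label{lem rep}
Let $U\in\Db(\zG)$ and $m\ge1$. Assume that $\Hom^*(U,U)$ is concentrated in
degree zero, that $\Hom^*(U,\nu^iU)=0$ for $2\le i\le m$ and for $-m\le i\le-1$,
and that $U,\nu U,\ldots,\nu^mU$ generate $\Db(\zG)$. Then $\zG$ is derived
equivalent to $(\End\,U)^{(m)}$.
\end{lem}
\begin{pf}
By Serre duality, $\Hom^*(\nu^iU,\nu^{i+1}U)$ is the bimodule $D\,\End\,U$ in
degree zero. Hence $\oplus_{i=0}^m\nu^iU$ is a tilting complex, and its
endomorphism algebra is $(\End\,U)^{(m)}$.\qed
\end{pf}

From now on, $a$ and $b$ are coprime, $N=a+b$ and $\theta=N/a$. The vertices of
the higher Auslander algebra $A=A(a,b)$ are the sequences of integers
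$1\le x_1<\cdots<x_a\le N$. The space $\Hom(P_x,P_{x'})$ has one basis element if
\begin{equation}\label{interlace}
x_1\le x'_1<x_2\le x'_2<\cdots<x_a\le x'_a,
\end{equation}
and is zero otherwise. The composite of two basis elements is a basis element
whenever (\ref{interlace}) allows it \cite{I,OT}. Reversing the sequences shows
that $A\cong A\op$. For $a=1$, we obtain the incidence algebra $H_N$ of a chain
with $N$ elements.

For a subset $y=\{y_0<\cdots<y_a\}$ of $\{0,\ldots,N\}$, let $M_y$ be the thin
module supported on the $x$ with $y_{j-1}<x_j\le y_j$ for all $j$. Thus
$P_x=M_{\{0\}\cup x}$. We use the following known facts (see \cite{I,OT} for the
first two and \cite{DJW,G} for the third).
\begin{enumerate}
\item[(A1)] For $w=\{w_0<\cdots<w_{a+1}\}\subset\{0,\ldots,N\}$, there is an
exact sequence
\[ 0\to M_{w\setminus w_{a+1}}\to\cdots\to M_{w\setminus w_1}\to
M_{w\setminus w_0}\to0. \]
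\item[(A2)] Let $y-1$ be obtained by subtracting $1$ from the elements of $y$,
modulo $N+1$. Then $\nu M_y\cong M_{y-1}$ if $0\in y$, and
$\nu M_y\cong M_{y-1}[a]$ otherwise.
\item[(A3)] We have $\nu_A^{N+1}\cong[ab]$.
\end{enumerate}

Let $L$ be the poset of the vertices $x$ such that
\[ x_j\le1+(j-1)\theta\qquad(1\le j\le a), \]
ordered componentwise. Reading $x_j$ as the position of the $j$-th north step, we
identify $L$ with $\Dyck(\zo)\op$, where $\zo$ is the path defining $\Tam(a,b)$.
We put $U=\oplus_{x\in L}P_x$.

\begin{lem}\label{lem strip}
The algebra $\End\,U$ is derived equivalent to $kL$.
\end{lem}
\begin{pf}
Let $L_j$ be the poset of the sequences $1\le x_1<\cdots<x_j$ satisfying the
first $j$ of the above bounds. Let $E_j$ be the algebra with vertex set $L_j$
defined as in (\ref{interlace}). Both $kL_j$ and $E_j$ are layered by $x_j$. We
have $E_1=kL_1$ and $E_a=\End\,U$.

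Let $g(i)=i-1$ for $1\le i\le1+(j-1)\theta$. Clearly
$kL_j=(kL_{j-1})\langle g\rangle$. We claim that $E_j=E_{j-1}\{g\}$. Consider a
basis morphism $(i,x)\to(i',x')$ between two vertices of the latter algebra,
before passing to the quotient. If it factors through a vertex $(i'',z)$ with
$z_{j-1}\ge i''$, then $x'_{j-1}\ge z_{j-1}\ge i$. Conversely, if
$x'_{j-1}\ge i$, then it factors through the deleted vertex $(i,x')$. So it
survives exactly when $x'_{j-1}<i$, which proves the claim.

By Corollary \ref{cor quot}, Lemma \ref{lem corner} and induction, we get
$E_j\approx E_{j-1}\langle g\rangle\approx kL_j$.\qed
\end{pf}

The next proposition says that $L$ is a fundamental domain for the Nakayama
functor. The tilting complex which it provides is the one studied in \cite{X}.

\begin{prop}\label{prop domain}
The object $U$ satisfies the hypotheses of Lemma \ref{lem rep} with $m=N-1$.
\end{prop}
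\begin{pf}
By (A2), $\nu^{N+1}U$ is a shift of $U$. For the vanishing conditions, it thus
suffices to show that $\Hom^*(P_x,\nu^iP_{x'})=0$ for $x,x'\in L$ and
$2\le i\le N$. Up to shift, $\nu^iP_{x'}$ is $M_z$, where $z=(\{0\}\cup x')-i$.
Suppose that $x$ lies in the support of $M_z$.

Since $x_1=1$, we have $z_0=0$. So $i=x'_t$ for some $t$, and $t\ge2$ because
$x'_1=1$. Put $j=a+2-t$. The elements $0$ and $x'_1=1$ give $z_{j-1}=N+1-i$ and
$z_j=N+2-i$, which forces $x_j=N+2-i$. Hence
\[ N+2=x_j+x'_t\le2+(j-1)\theta+(t-1)\theta=N+2. \]
So $(t-1)\theta$ is an integer. This is impossible, since $1\le t-1<a$ and $a$ is
prime to $N$.

For the generation, it suffices to show that every $M_y$ lies in
\[ \mathcal{T}=\thick(\nu^{-p}U\mid0\le p\le N-1). \]
Put $K_j=y_j-j\theta$ and $\mu(y)=\max_jK_j$. We use descending induction on
$\mu(y)$ and, for fixed $\mu(y)$, ascending induction on $\sum_jy_j$. Let $t$ be
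the least index with $K_t=\mu(y)$. Since $K_a\le K_0$, we have $t<a$, and so
$p=y_t\le N-1$.

Assume first that $K_j\le K_t+1-\theta$ for all $j>t$. Write $y-p=\{0\}\cup x$.
If $j=t+l\le a$, then
\[ x_l=K_j-K_t+l\theta\le1+(l-1)\theta. \]
Otherwise, let $j=t+l-a-1$. Then
\[ x_l=y_j-y_t+N+1\le(j-t)\theta+a\theta+1=1+(l-1)\theta. \]
Thus $x\in L$. By (A2), $M_y$ is a shift of $\nu^{-p}P_x$, so it lies in
$\mathcal{T}$.

Assume now that $K_j>K_t+1-\theta$ for some $j>t$, and put $q=y_j-1$. Then
$q-(j-1)\theta>\mu(y)$. In particular, $q\ne y_{j-1}$, so $q\notin y$. Let
$w=y\cup\{q\}$, and consider $z=w\setminus y_l$. If $l<j$, then $z_{j-1}=q$,
whence $\mu(z)>\mu(y)$. If $l\ge j$, then $z$ is componentwise smaller than $y$
and $z_t=y_t$, so $\mu(z)=\mu(y)$ and $z$ has a smaller sum. In both cases,
$M_z\in\mathcal{T}$ by induction. The exact sequence (A1) then shows that
$M_y\in\mathcal{T}$.\qed
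\end{pf}

The following consequence is due to Ladkani \cite{L2}.

\begin{cor}\label{cor rect}
For every algebra $\zG$ of finite global dimension, $\zG\otimes H_N$ is derived
equivalent to $\zG^{(N-1)}$.
\end{cor}
\begin{pf}
For $a=1$, Proposition \ref{prop domain} says that the simple projective
$H_N$-module $P_1$ satisfies the hypotheses of Lemma \ref{lem rep}. Each
$\nu^i\zG$ generates $\Db(\zG)$. Hence $\zG\boxtimes P_1$ satisfies these
hypotheses too.\qed
\end{pf}
\end{subsection}

\begin{subsection}{The fractional Calabi-Yau property}
We now prove Theorem \ref{thmC}.

\begin{thm}\label{thm CY}
Let $\zL=k\Tam(a,b)$. Then $\zL^{(N-1)}$ is derived equivalent to $A(a,b)$, and
$\nu_\zL^{N+1}\cong[(a-1)(b-1)]$.
\end{thm}
\begin{pf}
By Proposition \ref{prop domain} and Corollary \ref{cor rect}, $A$ is derived
equivalent to $(\End\,U)^{(N-1)}$, hence to $(\End\,U)\otimes H_N$. By Lemma
\ref{lem strip} and Theorem \ref{thmA}, $\End\,U$ is derived equivalent to
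$\zL\op$. Both $A$ and $H_N$ are isomorphic to their opposites. So $A$ is derived
equivalent to $\zL\otimes H_N$, and thus to $\zL^{(N-1)}$.

Equivalences commute with Serre functors, so (A3) gives $\nu^{N+1}X\cong X[ab]$
for every $X\in\Db(\zL\otimes H_N)$. Over $H_N$, we have
$\nu^{N+1}P_1\cong P_1[N-1]$. Take $X=P_x\boxtimes P_1$ and restrict to the
vertex $1$ of $H_N$. We obtain
\[ \nu_\zL^{N+1}P_x\cong P_x[d],\qquad d=ab-N+1=(a-1)(b-1), \]
for every element $x$ of $\Tam(a,b)$.

We conclude by an argument from \cite{Ro}. The functor $\nu_\zL^{N+1}[-d]$ is
given by an invertible complex of bimodules, and it fixes each $P_x$. This
complex is therefore isomorphic to $\zL$ twisted by an automorphism which fixes
the vertex idempotents. Such an automorphism multiplies the basis element
attached to $x\le y$ by a scalar $c(x,y)$, and $c(x,y)c(y,z)=c(x,z)$. If $o$ is
the least element of the lattice, then $c(x,y)=c(o,y)c(o,x)^{-1}$. So the
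automorphism is inner, and the functor is isomorphic to the identity.\qed
\end{pf}

Taking $(a,b)=(n,mn+1)$, we get the following corollary.

\begin{cor}
The incidence algebra of the $m$-Tamari lattice of size $n$ satisfies
$\nu^{(m+1)n+2}\cong[mn(n-1)]$.
\end{cor}
\end{subsection}

\begin{subsection}{Example}
Let $X_0=C_1$ and $X_1=C_2$, and write $iv$ for the element $(i,v)$. The poset
$\zS(X,\delta^2)$ is the Dyck lattice of type $A_2$, with covering relations
\[ 00<01<11,\qquad00<10<11,\qquad11<12. \]
The summands of the tilting module of Corollary \ref{cor adj} are the thin
modules with the following supports.
\[
\begin{array}{c|c|c|c|c}
T_{00}&T_{01}&T_{10}&T_{11}&T_{12}\\ \hline
\ 00,10\ &\ 00,01,10,11,12\ &\ 10\ &\ 10,11\ &\ 10,11,12\
\end{array}
\]
The irreducible morphisms in $\add T$ form the two paths
\[ T_{00}\to T_{01}\to T_{12},\qquad T_{00}\to T_{10}\to T_{11}\to T_{12}, \]
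whose composites agree. Thus $\End\,T$ is the incidence algebra of the pentagon,
which is the Tamari lattice $\Tam(3,4)$. Both algebras are derived equivalent to
a hereditary algebra of type $D_5$. In accordance with Theorem \ref{thm CY}, they
satisfy $\nu^8\cong[6]$.
\end{subsection}
\end{section}

\begin{thebibliography}{99}

\bibitem{ABST1} I. Assem, T. Br\"ustle, R. Schiffler and G. Todorov, Cluster
categories and duplicated algebras, J. Algebra 305 (2006), 548--561.

\bibitem{ABST2} I. Assem, T. Br\"ustle, R. Schiffler and G. Todorov, $m$-cluster
categories and $m$-replicated algebras, J. Pure Appl. Algebra 212 (2008),
884--901.

\bibitem{CPS} C. Ceballos, A. Padrol and C. Sarmiento, The $\nu$-Tamari lattice
via $\nu$-trees, $\nu$-bracket vectors, and subword complexes, Electron. J.
Combin. 27 (2020).

\bibitem{C1} F. Chapoton, On the categories of modules over the Tamari posets,
in: Associahedra, Tamari lattices and related structures, Progr. Math. 299,
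Birkh\"auser, 2012.

\bibitem{C2} F. Chapoton, Posets and fractional Calabi-Yau categories, preprint,
2023.

\bibitem{CLR} F. Chapoton, S. Ladkani and B. Rognerud, On derived equivalences
for categories of generalized intervals of a finite poset, preprint, 2018.

\bibitem{DJW} T. Dyckerhoff, G. Jasso and T. Walde, Simplicial structures in
higher Auslander-Reiten theory, Adv. Math. 355 (2019).

\bibitem{G} T. Gottesman, Fractionally Calabi-Yau lattices that tilt to higher
Auslander algebras of type $A$, preprint, 2024.

\bibitem{HRS} D. Happel, I. Reiten and S. O. Smal\o, Tilting in abelian
categories and quasitilted algebras, Mem. Amer. Math. Soc. 120 (1996), no. 575.

\bibitem{IT} C. Ingalls and H. Thomas, Noncrossing partitions and
representations of quivers, Compos. Math. 145 (2009), 1533--1562.

\bibitem{I} O. Iyama, Cluster tilting for higher Auslander algebras, Adv. Math.
226 (2011), 1--61.

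\bibitem{K} M. Kleinau, Cambrian lattices are fractionally Calabi-Yau via
2-cluster combinatorics, preprint, 2026.

\bibitem{L1} S. Ladkani, Universal derived equivalences of posets of cluster
tilting objects, preprint, 2007.

\bibitem{L2} S. Ladkani, On derived equivalences of lines, rectangles and
triangles, J. Lond. Math. Soc. 87 (2013), 157--176.

\bibitem{OT} S. Oppermann and H. Thomas, Higher-dimensional cluster
combinatorics and representation theory, J. Eur. Math. Soc. 14 (2012),
1679--1737.

\bibitem{PV} L.-F. Pr\'eville-Ratelle and X. Viennot, The enumeration of
generalized Tamari intervals, Trans. Amer. Math. Soc. 369 (2017), 5219--5239.

\bibitem{Re} N. Reading, Cambrian lattices, Adv. Math. 205 (2006), 313--353.

\bibitem{Ri1} J. Rickard, Morita theory for derived categories, J. London Math.
Soc. 39 (1989), 436--456.

\bibitem{Ri2} J. Rickard, Derived equivalences as derived functors, J. London
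Math. Soc. 43 (1991), 37--48.

\bibitem{Ro} B. Rognerud, The bounded derived categories of the Tamari lattices
are fractionally Calabi-Yau, Adv. Math. 389 (2021).

\bibitem{X} W. Xing, Replicated algebras derived equivalent to higher Auslander
algebras of type $A$, preprint, 2025.

\bibitem{Y} E. Y{\i}ld{\i}r{\i}m, The Coxeter transformation on cominuscule
posets, Algebr. Represent. Theory 22 (2019).

\end{thebibliography}

\end{document}
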